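\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\begin{abstract}
We prove that the filtered Fourier integrator of Ostermann, Rousset and Schratz for the periodic defocusing cubic Schr\"odinger equation converges at an algebraic rate for data in $H^s$, for every $s>-\frac12$. The time step is unchanged. The starting value is filtered more strongly, and the output is multiplied by the phase of the Wick renormalization. Earlier convergence rates on the torus require $s>0$. The data may be large, and the error bound grows only linearly in time, up to a negative power of the step size. The analysis rests on a H\"older stability estimate for the exact flow, which we derive from the Weyl solutions of the Lax operator. An example shows that the range $s>-\frac12$ is optimal.
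\end{abstract}

\title[]{Fourier integrator for periodic NLS: error estimates down to the scaling exponent via Weyl solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is concerned with the time integration of the defocusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu=-\partial_x^2u+|u|^2u,\qquad (t,x)\in\R\times\T,\quad \T=\R/2\pi\mathbb Z,
\end{equation}
which is globally well-posed in $L^2$ \cite{B}. Ostermann, Rousset and Schratz \cite{ORS} constructed a filtered Fourier integrator for \eqref{nls} and used discrete Bourgain spaces to prove its convergence in $L^2$ for data in $H^s$, $0<s\le1$. Their order ranges from $\frac s2$ for $s\le\frac14$ to almost $s-\frac18$ for $s>\frac12$. Other schemes have since raised these orders, see \cite{LW,OY}. The recent method of Cao, Li, Wu and Yao \cite{CLWY} reaches almost $\frac{3s}2$ for $s\le\frac12$ and $\frac{1+s}2$ for $\frac12<s\le1$.

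These estimates need $s>0$, although the scaling exponent of \eqref{nls} is $-\frac12$, and they concern a fixed time interval. Two obstacles account for this.
\begin{enumerate}
\item[(A)] Equation \eqref{nls} is ill-posed for data of infinite mass \cite{GO}. One has to pass to $w=\e^{2itm(u)}u$, where $m(u)$ is the mean of $|u|^2$. This function solves the renormalized equation
\begin{equation}\label{wick}
i\partial_tw=-\partial_x^2w+\bigl(|w|^2-2m(w)\bigr)w .
\end{equation}
Even the flow of \eqref{wick} is not uniformly continuous on bounded sets of $H^s$, $s<0$ (see \cite{OW}). This excludes stability proofs by contraction in Bourgain spaces.
\item[(B)] Iterating a local stability estimate gives a constant that is exponential in the time and in a power of the mass. A datum in $H^s$, $s<0$, truncated at frequency $N$ has mass up to $N^{2|s|}$. Such constants can therefore lead to logarithmic rates at best.
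\end{enumerate}

Concerning (A), solutions of \eqref{wick} were constructed without uniqueness for $s>-\frac18$ in \cite{GO}, and a priori bounds for $s>-\frac12$ are proved in \cite{KVZ}. The equation is well-posed in Fourier--Lebesgue spaces \cite{GH,OW}, and white noise data are treated in \cite{WN}. On the line, well-posedness for $s>-\frac12$ was proved in \cite{HKV} with the help of local smoothing, which is absent on the torus. An error estimate needs more than continuity of the flow, namely a modulus of continuity of power type.

In this work we prove such a modulus and overcome both obstacles. The scheme, recalled in \eqref{scheme} below, is the one used in \cite{ORS} for the roughest data. It starts from $u^0_\tau=\Pi_Nu_0$, where $\Pi_N$ is a filter at frequency $N$. For $u_0\notin L^2$, the solution of \eqref{wick} means the limit of the solutions issued from any sequence of $L^2$ data that tends to $u_0$ in $H^s$. This limit exists by Theorem~\ref{stab}.

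\begin{theorem}\label{main}
Let $\|u_0\|_{H^s}\le R$ and $t_n=n\tau$, and let $u^n_\tau$ be given by \eqref{scheme} with $N=\tau^{-\beta}$.
\begin{itemize}
\item[(i)] For $-\frac12<\sigma<s\le0$ there are $\beta,\delta>0$, depending only on $s-\sigma$, and $C,\tau_0>0$, depending only on $s,\sigma,R$, such that for $\tau\le\tau_0$ the solution $w$ of \eqref{wick} with datum $u_0$ satisfies
\[
\bigl\|\e^{2it_nm(u^0_\tau)}u^n_\tau-w(t_n)\bigr\|_{H^\sigma}\le C(1+t_n)\,\tau^\delta,\qquad 0\le t_n\le\tau^{-\delta}.
\]
\item[(ii)] For $0<s\le1$ there are $\beta,\delta>0$, depending only on $s$, and $C,\tau_0>0$, depending only on $s,R$, such that for $\tau\le\tau_0$ the solution $u$ of \eqref{nls} with datum $u_0$ satisfies
\[
\|u^n_\tau-u(t_n)\|_{L^2}\le C(1+t_n)\,\tau^\delta,\qquad 0\le t_n\le\tau^{-\delta}.
\]
\item[(iii)] For $s=-\frac12$ there is $R$ for which no method that reads a prescribed finite set of Fourier modes of $u_0$ for each $\tau$ converges to $w$ uniformly for $\|u_0\|_{H^{-1/2}}\le R$ and $t_n\le1$. This holds in every norm $H^\sigma$, even if only smooth data are admitted.
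\end{itemize}
\end{theorem}

Cases (i) and (iii) determine the whole Sobolev range in which the integrator converges with a rate. To our knowledge, (i) is the first error estimate for a time discretization of \eqref{wick} that covers arbitrary data in a negative Sobolev space. Case (ii) gives convergence for rough data on time intervals of length $\tau^{-\delta/2}$.

We do not determine the optimal order. The proof gives $\delta=c(s-\sigma)^7$ in (i) and $\delta=cs$ in (ii), with a small absolute constant $c$. For $s>0$ and a fixed time interval, the orders of \cite{ORS,CLWY} are thus better. The order must degenerate as $s\to-\frac12$, since Proposition~\ref{example} implies $\delta\le1+2s$ for $s<0$.

The main idea is to compare the flow of \eqref{wick} with a regularized flow that commutes with it, as in the method of Killip and Vi\c san \cite{KV}. Two further arguments make this quantitative on the torus. First, the Lipschitz constant of the regularized flow is \emph{polynomial} in all parameters. Its derivative is a contour integral of squared Weyl solutions, in the spirit of \cite{Kaup}. The integrand can be exponentially large, but a subharmonicity argument shows that the large part integrates to zero. Second, the difference of the two flows is a rotation of the isospectral torus. Its angles can be reduced modulo $2\pi$, and this replaces local smoothing. Here we use the Birkhoff coordinates of Gr\'ebert and Kappeler \cite{GK}. The use of Dirichlet integrals of the quasimomentum goes back to \cite{KK}, and the description of the Hamiltonian and its frequencies by powers of the quasimomentum to \cite{Ko,KM}.

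We now state the scheme. Let $0\le\chi\le1$ be a smooth even cutoff with $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. Set $\Pi_L=\chi^2(-i\partial_x/L)$ and $K=\tau^{-1/2}$. Then
\begin{equation}\label{scheme}
\begin{gathered}
u^{n+1}_\tau=\Phi_\tau(u^n_\tau),\qquad u^0_\tau=\Pi_Nu_0,\\
\Phi_\tau(f)=\e^{i\tau\partial_x^2}f-i\Pi_K\int_0^\tau\e^{i(\tau-r)\partial_x^2}\Bigl[\bigl(\e^{-ir\partial_x^2}\Pi_K\overline f\bigr)\,\e^{ir\partial_x^2}(\Pi_Kf)^2\Bigr]\dd r .
\end{gathered}
\end{equation}
The integral is evaluated in closed form in \cite[Lemma 5.2]{ORS}, so a step costs a fixed number of fast Fourier transforms of size $O(K)$.

\subsection*{Outline of the paper}
Section~\ref{sec2} states the stability theorem and collects a priori bounds. Section~\ref{sec3} treats the regularized flows, and section~\ref{sec4} compares them with the exact flow. The local and global errors are estimated in sections~\ref{sec5} and~\ref{sec6}, and Theorem~\ref{main} is proved in section~\ref{sec7}. Section~\ref{sec8} contains the proof of the key cancellation lemma. The example behind (iii) is given in section~\ref{sec9}.

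\subsection*{Notations}
The measure on $\T$ has total mass one, so $m(f)=\|f\|_{L^2}^2$. We set $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$ and $\|f\|_{r,\kappa}=\|(4\kappa^2-\partial_x^2)^{r/2}f\|_{L^2}$. Constants in $\lesssim$ and $\sim$ depend only on $s,\sigma,R$ and $\chi$. For a $2\times2$ matrix $X$, $\|X\|$ is the operator norm, $\adj X$ is the adjugate, and $X^\sharp=\sigma_1\overline X\sigma_1$. Here $\sigma_1,\sigma_3$ are the Pauli matrices.

\section{Cauchy problem for \eqref{wick}}\label{sec2}

Let $S_t$ be the flow of \eqref{wick} on $L^2$.

\begin{theorem}\label{stab}
Let $-\frac12<\sigma<s<0$ and $\theta=c_0(s-\sigma)^3$, where $c_0>0$ is a small absolute constant. For $f_1,f_2\in L^2$ with $\|f_j\|_{H^s}\le R$ and all $t\in\R$,
\[
\|S_tf_j\|_{H^s}\lesssim1,\qquad \|S_tf_1-S_tf_2\|_{H^\sigma}\lesssim\langle t\rangle\,\|f_1-f_2\|_{H^\sigma}^\theta .
\]
The flow has a unique continuous extension $H^s\to\mathcal C(\R,H^s)$, which obeys the same bounds.
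\end{theorem}

The proof is completed in section~\ref{sec4}. Until then we work with $q=w/\sqrt2$, which solves
\begin{equation}\label{qeq}
i\partial_tq=-\partial_x^2q+2|q|^2q-4m(q)q,
\end{equation}
and we keep the name $S_t$. For $q\in\mathcal C(\T)$, consider the Zakharov--Shabat system on the line,
\[
\partial_x\psi=\mathcal A\psi,\qquad \mathcal A=-i\lambda\sigma_3+Q,\qquad Q=\begin{pmatrix}0&q\\ \overline q&0\end{pmatrix}.
\]
Its transfer matrix $M(x,y;\lambda)$ from $y$ to $x$ is entire, has determinant one, and satisfies $M(\overline\lambda)=M(\lambda)^\sharp$. Every solution obeys
\begin{equation}\label{flux}
\partial_x(|\psi_1|^2-|\psi_2|^2)=2\Im\lambda\,|\psi|^2 .
\end{equation}
Hence for $\lambda\in\C_+$ there are Floquet solutions $\psi_\pm$ that decay at $\pm\infty$, called the Weyl solutions. They are parallel to $(a,1)^T$ and $(1,b)^T$ respectively, with $|a|,|b|<1$. The functions $a,b$ are periodic in $x$, holomorphic in $\lambda$ and real analytic in $q$, and they solve
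\begin{equation}\label{ric}
\partial_xa=-2i\lambda a+q-\overline qa^2,\qquad \partial_xb=2i\lambda b+\overline q-qb^2 .
\end{equation}
The Floquet multipliers are $\e^{\pm2\pi ip}$, where $p=\lambda-i\int_\T\overline qa$ is the quasimomentum. The projection on $\psi_\pm(x)$ along $\psi_\mp(x)$ is $P_\pm=\frac12(I\mp g)$, where
\begin{equation}\label{g}
g=\frac1{1-ab}\begin{pmatrix}1+ab&-2a\\2b&-1-ab\end{pmatrix},\qquad \partial_xg=[\mathcal A,g],\qquad g^2=I .
\end{equation}
We set $h=g_{11}$, $\gamma=\Im p$ and $v=\gamma-\Im\lambda$. Note that $\Re h>0$. Differentiation of the multiplier and \eqref{flux} give
\begin{equation}\label{pv}
p'=\int_\T h,\qquad v=2\Im\lambda\int_\T\frac{|a|^2}{1-|a|^2}.
\end{equation}
In the lower half-plane we define $p(\overline\lambda)=\overline{p(\lambda)}$, $g(\overline\lambda)=-g(\lambda)^\sharp$ and $P_\pm(\overline\lambda)=P_\pm(\lambda)^\sharp$.

\begin{lemma}\label{pert}
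Let $-\frac12<r<0$ and $\kappa\ge1$, and let $\epsilon=\kappa^{-1/2-r}\|q\|_{r,\kappa}$ be small in terms of $r$. Then, at $\lambda=i\kappa$ and with constants depending only on $r$,
\[
\|a\|_{L^\infty}\lesssim\epsilon,\qquad \|a-(\partial_x-2\kappa)^{-1}q\|_{1+r,\kappa}\lesssim\epsilon^2\|q\|_{r,\kappa}.
\]
For two such potentials, $\|a-\tilde a\|_{1+r,\kappa}\sim\|q-\tilde q\|_{r,\kappa}$. The analogous estimates hold for $b$.
\end{lemma}

\begin{proof}
Since $1+r>\frac12$, the Sobolev and product estimates on the circle of length $2\pi\kappa$ give
\[
\|f\|_{L^\infty}\lesssim\kappa^{-1/2-r}\|f\|_{1+r,\kappa},\qquad \|f_1f_2\|_{r,\kappa}\lesssim\kappa^{-1/2-r}\|f_1\|_{r,\kappa}\|f_2\|_{1+r,\kappa}.
\]
Thus $a\mapsto(\partial_x-2\kappa)^{-1}(q-\overline qa^2)$ is a contraction on the ball $\|a\|_{1+r,\kappa}\le2\|q\|_{r,\kappa}$. Its fixed point has modulus less than one, so it corresponds to $\psi_+$ by \eqref{flux}. All the estimates follow from the fixed point equation.
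\end{proof}

A continuous curve $t\mapsto q^t$ in $\mathcal C(\T)$ is called \emph{isospectral} if $p$ is constant along it. Smooth solutions of \eqref{qeq} are isospectral \cite{GK}. The next argument is that of \cite{KVZ}.

\begin{cor}\label{apriori}
Let $q^t$ be isospectral and $\|q^0\|_{H^s}\le R$. There is $\kappa_0$ such that for all $\kappa\ge\kappa_0$ and all $t$:
\begin{itemize}
\item[(a)] if $-\frac12<s<0$, then $\|q^t\|_{s,\kappa}\lesssim\|q^0\|_{s,\kappa}$;
\item[(b)] if $0<s\le\frac12$ and $m(q^t)$ is constant, then $\|(1-\Pi_\kappa)q^t\|_{L^2}\lesssim\kappa^{-s}$.
\end{itemize}
\end{cor}

\begin{proof}
As long as $\epsilon=\kappa^{-1/2-s}\|q\|_{s,\kappa}$ is small, \eqref{pv} and Lemma~\ref{pert} give
\[
\int_\kappa^\infty v(iy)y^{2s}\dd y\sim\int_\kappa^\infty y^{1+2s}\|a(iy)\|_{L^2}^2\dd y\sim\|q\|_{s,\kappa}^2 ,
\]
with constants depending only on $s$. Indeed, $\int_\kappa^\infty y^{1+2s}(4y^2+k^2)^{-1}\dd y\sim(4\kappa^2+k^2)^s$, and the nonlinear part of $a$ contributes at most $C\int_\kappa^\infty y^{-3-4s}\dd y\,\|q\|_{s,\kappa}^6\lesssim\epsilon^4\|q\|^2_{s,\kappa}$. The left side is conserved, so (a) follows by a continuity argument.

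For (b), use Lemma~\ref{pert} with $r=-\frac14$ and $\epsilon\lesssim\kappa^{-1/2}$. It gives
\[
m(q)-2\kappa v(i\kappa)=\sum_k\frac{k^2}{4\kappa^2+k^2}|\hat q_k|^2+O(\kappa^{-1}),
\]
and the left side is again conserved.
\end{proof}

From now until the end of section~\ref{sec6}, $-\frac12<\sigma<s<0$. We take $\kappa_0\ge3$ so large that for $\kappa\ge\kappa_0$ Lemma~\ref{pert} applies to all potentials under consideration, with $|a|,|b|\le\frac12$ at $i\kappa$.

\begin{lemma}\label{transfer}
Let $\|q\|_{H^\sigma}\lesssim1$ and $d=\langle\lambda\rangle/|\Im\lambda|$. Then $|1-ab|\gtrsim d^{-1}$, $\|P_\pm\|\lesssim d$, and
\begin{align}
\|M(x,y;\lambda)P_\pm(y)\|&\lesssim d^{3/2}\e^{-|\Im\lambda||x-y|}&&\text{if }\pm(x-y)\ge0,\label{decay}\\
\log\|M(x,y;\lambda)\|&\lesssim\log(2+|\xi|)+\langle x-y\rangle\gamma(\xi+i)&&\text{if }\xi\in\R,\ |\lambda-\xi|\le2.\label{growth}
\end{align}
Moreover, $\gamma(\xi+i)\lesssim\langle\xi\rangle$.
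\end{lemma}

\begin{proof}
Let $\lambda\in\C_+$. The Schwarz--Pick lemma between $\lambda$ and $i(\kappa_0+|\lambda|)$ gives $1-|a|\gtrsim d^{-1}$ and $1-|b|\gtrsim d^{-1}$. This proves the first two bounds. The function $\nu=|\psi_{+,2}|^2-|\psi_{+,1}|^2$ satisfies
\[
\nu\le|\psi_+|^2\lesssim d\,\nu,\qquad \nu'\le-2\Im\lambda\,\nu,\qquad \nu(x+2\pi)=\e^{-4\pi\gamma}\nu(x),
\]
and $\psi_-$ behaves symmetrically. This gives \eqref{decay}, and also $\|M\|\lesssim d^{3/2}\e^{\gamma(|x-y|+2\pi)}$.

To obtain \eqref{growth}, average the subharmonic function $\log\|M\|$ over a unit disc. Here $\log d$ is integrable, and the Herglotz representation gives $\iint_{\C_+\cap\{|\lambda-\xi|<3\}}\gamma\lesssim\gamma(\xi+i)$. Finally, $\gamma$ increases with $\Im\lambda$ because $\Re p'>0$. Harnack's inequality then gives $\gamma(\xi+i)\lesssim\gamma(i(\kappa_0+|\xi|))\lesssim\langle\xi\rangle$.
\end{proof}

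\section{Polynomial stability of the regularized flows}\label{sec3}

For $\kappa\ge\kappa_0$ and $c\in\C$, consider the equation
\begin{equation}\label{reg}
\partial_tq=X^c(q):=c\,g_{12}(i\kappa)+\overline c\,g_{12}(-i\kappa).
\end{equation}
By \eqref{g}, it is equivalent to $\partial_t\mathcal A-\partial_xV+[\mathcal A,V]=0$, where
\begin{equation}\label{V}
V=\frac i2\Bigl(\frac{c\,g(i\kappa)}{i\kappa-\lambda}+\frac{\overline c\,g(-i\kappa)}{-i\kappa-\lambda}\Bigr).
\end{equation}
Thus the monodromy matrix evolves by $\partial_tM=[V,M]$. In particular the flow is isospectral, and $\partial_t\psi=V\psi$ transports the directions of the Weyl solutions. By Lemma~\ref{pert} and Corollary~\ref{apriori}, along the orbit of a continuous datum with $\|q\|_{H^\sigma}\lesssim1$ we have
\begin{equation}\label{DX}
\|X^c\|_{L^\infty}+\|DX^c\|_{H^\sigma\to L^\infty}\lesssim|c| .
\end{equation}
So the solution is global in $\mathcal C(\T)$. Let $\Theta_c$ be the time-one map.

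\begin{proposition}\label{poly}
For continuous $q,\tilde q$ in a bounded set of $H^\sigma$,
\[
\|\Theta_cq-\Theta_c\tilde q\|_{H^\sigma}\lesssim(\kappa+|c|)^{100}\,\|q-\tilde q\|_{H^\sigma}.
\]
\end{proposition}

Gronwall's lemma would only give the factor $\e^{C|c|}$. The gain comes from the following lemma. Its proof is independent of the rest of the paper and is given in section~\ref{sec8}.

\begin{lemma}\label{cancel}
Let $B$ and $H$ exceed a suitable absolute constant, let $\Lambda\ge1$, and set $\eta=H^{-6}$. Let $T$ be a holomorphic matrix function on $\{|\Re\lambda|<3B,\ |\Im\lambda|<2\}$ with $\|T\|\le\e^H$. Off the real axis, let $T=T_++T_-$ with $T_\pm$ continuous and $T_\pm(\overline\lambda)=T_\pm(\lambda)^\sharp$. Assume that for $|\Im\lambda|\ge H^{-10}$,
\[
\|T_+\|\,\|T_-\|\le\Lambda^2,\qquad\text{and}\qquad \|T_-\|\le\Lambda\ \text{ if }|\Re\lambda|\ge B .
\]
Then every complex quadratic form $\mathcal Q$ with $|\mathcal Q(X)|\le\|X\|^2$ satisfies
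\[
\Bigl|\int_{-2B}^{2B}\bigl[\mathcal Q(T_-(\xi+i\eta))-\mathcal Q(T_-(\xi-i\eta))\bigr]\dd\xi\Bigr|\lesssim B\Lambda^2 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{poly}]
Let $q^t=\Theta_{tc}q$. A dot denotes the derivative with respect to the datum in a direction $\dot q\in\mathcal C(\T)$.

\emph{Step 1: a formula for $\dot q^1$.} Fix $x$, and let $Z(\lambda)$ be the propagator of $\partial_t\psi=V(x,t,\lambda)\psi$ from $t=0$ to $t=1$. It is holomorphic except at $\pm i\kappa$, and $\det Z=1$. At infinity, $Z=I+O(\lambda^{-1})$ and $Z_{12}=-\frac i{2\lambda}(q^1-q)(x)+O(\lambda^{-2})$. Writing $\Res$ for the sum of the residues at $\pm i\kappa$, we get
\[
\dot q^1(x)-\dot q(x)=2i\Res(\dot ZZ^{-1})_{12}.
\]
For $\lambda\in\C_+$, let $\mathsf F_t=\bigl(\begin{smallmatrix}1&a\\b&1\end{smallmatrix}\bigr)$ at the point $(x,t)$. Then $Z=\mathsf F_1\operatorname{diag}(\rho_-,\rho_+)\mathsf F_0^{-1}$, where
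\[
\log\rho_-=\int_0^1(V_{11}+V_{12}b)\dd t,\qquad \log\rho_+=\int_0^1(V_{21}a+V_{22})\dd t .
\]
Since $g\psi_\pm=\mp\psi_\pm$, the singular part of $\log\rho_\pm$ is $\mp\frac{ic}{2(i\kappa-\lambda)}$. It does not depend on $q$, so $\dot\rho_\pm/\rho_\pm$ is holomorphic in $\C_+$. Hence, modulo functions holomorphic in $\C_+$,
\[
\dot ZZ^{-1}\equiv-ZYZ^{-1}\equiv-Z(P_-YP_++P_+YP_-)Z^{-1},\qquad Y=\dot{\mathsf F}_0\mathsf F_0^{-1}.
\]
In the last step we used that $P_\pm YP_\pm$ is a holomorphic scalar multiple of $P_\pm$, and that $ZP_\pm Z^{-1}$ is the corresponding projection of $q^1$.

The variation $\dot\psi_\pm$ solves $\partial_x\dot\psi_\pm=\mathcal A\dot\psi_\pm+\dot Q\psi_\pm$, decays at $\pm\infty$, and differs from $Y\psi_\pm$ by a multiple of $\psi_\pm$. Variation of constants gives
\[
P_-YP_+=-\int_x^\infty M(x,y)(P_-\dot QP_+)(y)M(y,x)\dd y,
\]
and similarly $P_+YP_-=\int_{-\infty}^xM(x,y)(P_+\dot QP_-)(y)M(y,x)\dd y$. Set $T=ZM(x,y)$ and $T_\pm=TP_\pm(y)$, so that $\adj T_\pm=P_\mp(y)T^{-1}$. The lower half-plane is handled by applying $\sharp$. We obtain
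\begin{equation}\label{kernel}
\frac{\dot q^1(x)-\dot q(x)}{2i}=\int_x^\infty\Res\bigl(T_-\dot Q(y)\adj T_-\bigr)_{12}\dd y-\int_{-\infty}^x\Res\bigl(T_+\dot Q(y)\adj T_+\bigr)_{12}\dd y .
\end{equation}

\emph{Step 2: the bound in $L^\infty$.} We estimate the first integral; the second is symmetric. Let $B=C_0(\kappa+|c|)$ with $C_0$ large. By \eqref{V}, $\|Z\|\le\e^{B/2}$ at distance at least one from $\pm i\kappa$, and $\|Z\|\lesssim1$ for $|\lambda|\ge B$.

For $y-x\ge B$, compute the residues on circles of radius one. There \eqref{decay} gives $\|T_-\|^2\lesssim\e^{B-2(y-x)}$, so these $y$ contribute $O(\|\dot q\|_{L^\infty})$.

For $0\le y-x\le B$, we apply Lemma~\ref{cancel} with $H=B^3$. By \eqref{growth}, $\log\|T\|\le CB^2\le H$ in the rectangle. The matrix $T$ has determinant one and maps the Weyl directions at $(y,0)$ to those at $(x,1)$. Unit vectors in the latter two directions have a determinant of modulus at least $\frac12|1-ab|\gtrsim d^{-1}$. Together with $\|P_\pm\|\lesssim d$, this gives
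\[
\|T_+\|\,\|T_-\|\lesssim d^3 .
\]
Also $\|T_-\|\lesssim d^{3/2}$ for $|\lambda|\ge B$, by \eqref{decay}. So the hypotheses hold with $\Lambda^2\sim B^{93}$. Compute the residues on the boundaries of the two rectangles $|\Re\lambda|\le2B$, $\eta\le\pm\Im\lambda\le2B$. The two sides next to the real axis are controlled by the lemma, because $\adj$ is linear. On the other sides $\|T_-\|\lesssim\Lambda$. Integrating in $y$, we find $\|\dot q^1\|_{L^\infty}\lesssim B^{95}\|\dot q\|_{L^\infty}$.

\emph{Step 3: the bound in $H^\sigma$.} Duhamel's formula for $\dot q^t-\dot q$ reads
\[
\dot q^1-\dot q=\int_0^1D\Theta_{(1-t)c}(q^t)\bigl[DX^c(q^t)\dot q\bigr]\dd t .
\]
By Step 2 and \eqref{DX}, the right side is $O(B^{96}\|\dot q\|_{H^\sigma})$ in $L^\infty$. It remains to integrate along the segment from $q$ to $\tilde q$.
\end{proof}

\section{Estimates of the exact solution on isospectral tori}\label{sec4}

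We use the following facts from \cite{GK}, rescaled to period $2\pi$.
\begin{itemize}
\item The function $p$ is continuous up to $\R$. It is real on the spectrum $E$. On the $n$-th open gap $G_n$ it equals $\frac n2+i\gamma$ with $\gamma>0$, and $\gamma^2$ is analytic on $\overline{G_n}$ with simple zeros at the ends. At a closed gap the monodromy matrix is $\pm I$.
\item Finite-gap potentials are smooth and dense in $L^2$.
\item The functions $I_n=\frac2\pi\int_{G_n}\gamma$, whose sum is $m(q)$, are the actions of global Birkhoff coordinates. Hence the flows $\partial_tq=-i\,\partial I_n/\partial\overline q$ are isospectral, commute, and are $2\pi$-periodic.
\end{itemize}
In this section $q$ is a finite-gap potential with $\|q\|_{H^s}\lesssim1$. Its orbit under these flows is a torus, which is bounded in $H^s$ by Corollary~\ref{apriori}. No constant below depends on the number of gaps. We write
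\[
\alpha=-s\in(0,\tfrac12),\qquad G=\bigcup_nG_n,\qquad \lambda=\xi+iy,
\]
and values on $\R$ are taken from above.

The monodromy matrix equals $\cos(2\pi p)I-i\sin(2\pi p)g$. Thus $p$ and $g$ are holomorphic off $\overline G$. The matrix $g$ changes sign across $G$ and has at most inverse square root singularities at the ends of the gaps. Since $\|g\|\lesssim d$, it is also holomorphic at infinity, where it equals $\sigma_3$. From \eqref{g} and \eqref{pv} we compute
\begin{equation}\label{exp}
g_{12}=\frac{iq}\lambda-\frac{\partial_xq}{2\lambda^2}+\frac{i(-\partial_x^2q+2|q|^2q)}{4\lambda^3}+\dots,\qquad
p=\lambda+\frac1\pi\int_G\frac{\gamma(\xi')\dd\xi'}{\xi'-\lambda}=\lambda-\frac{m(q)}{2\lambda}+\dots
\end{equation}

\begin{lemma}\label{quasi}
For $L\ge1$ and $D_L=\C_+\cap\{|\lambda|<L\}$,
\[
\int_{-L}^L\gamma\lesssim L^{2\alpha},\qquad \sup_{D_L}|p-\lambda|\lesssim L^\alpha,\qquad \iint_{D_L}|\nabla v|^2\lesssim L^{2\alpha},\qquad |G\cap[-L,L]|\lesssim L^{1/2+\alpha}.
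\]
\end{lemma}

\begin{proof}
We may assume $L\ge\kappa_0$. By \eqref{pv} and Lemma~\ref{pert}, $v(iL)\lesssim L^{2\alpha-1}$. Since $v$ is the Poisson integral of $\gamma|_\R$, the first bound follows. So does $v\lesssim L^{2\alpha}/y$ on $D_{3L}$. As $\gamma$ increases with $y$, this gives $v\lesssim L^\alpha$ on $D_L$.

Now fix $y\le L$. Apply the weak $(1,1)$ inequality to the part $|\xi'|\le4L$ of the integral in \eqref{exp}; the remaining part is $O(L^{2\alpha-1})$ on $D_{3L}$. We get $|p-\lambda|\lesssim L^\alpha$ for $|\xi|\le2L$, outside a set of measure less than $L^\alpha$. Since $\Re p$ increases with $\xi$, the second bound follows.

We have $v=0$ on $E$ and $\partial_yv=-1$ on $G$. With $\phi=\chi(|\lambda|/L)$, Caccioppoli's inequality therefore reads
\[
\iint\phi^2|\nabla v|^2\le2\int_G\phi^2\gamma+4\iint v^2|\nabla\phi|^2\lesssim L^{2\alpha}.
\]
Finally, the even extension of $\gamma$ is harmonic in the disc with diameter $G_n$ and is at least $|y|$ on its boundary. Hence $|G_n|^2\lesssim\int_{G_n}\gamma$. By the second bound, only $O(L)$ gaps meet $[-L,L]$, and they lie in $[-CL,CL]$. The Cauchy--Schwarz inequality gives the last bound.
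\end{proof}

\begin{lemma}\label{gap}
For $L\ge2$, we have $\displaystyle\int_{G\cap[-L,L]}\int_\T\|g(x,\xi)\|\dd x\dd\xi\lesssim L^{1/2+\alpha}\log L$.
\end{lemma}

\begin{proof}
Since $\|g\|\lesssim1+|h|$, it suffices to estimate $h$, and we may assume $L\ge\kappa_0$. By the symmetry of $g$, the function $h$ is imaginary on $G$, and $h=(1+|g_{12}|^2)^{1/2}\ge1$ on $E$. Let $\omega_L$ be the Poisson measure at $iL$. As in the proof of Zygmund's $L\log L$ theorem, Poisson's formula for $\Re(h\log h)$ gives
\begin{equation}\label{zyg}
\frac\pi2\int_G|h|\dd\omega_L=\int_Eh\log h\dd\omega_L-\Re(h\log h)(iL).
\end{equation}
The last term is $O(L^{2\alpha-1})$ by Lemma~\ref{pert}. On $E$ we have $h\log h\le(h-1)(1+\log h)$ and $h\le\|M(x+2\pi,x)\|/|\sin2\pi p|$. By \eqref{growth} and \eqref{pv},
\begin{equation}\label{three}
\int_\T h\log h\lesssim(p'-1)\Bigl(\log(2+|\xi|)+\log\frac1{|\sin2\pi p|}+v(\xi+i)\Bigr).
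\end{equation}
We claim that the integral of the right side over $E\cap[-L,L]$ is $O(L^{1/2+\alpha}\log L)$. By Lemma~\ref{quasi},
\[
\int_{E\cap[-L,L]}(p'-1)=\bigl[\Re p-\xi\bigr]_{-L}^L+|G\cap[-L,L]|\lesssim L^{1/2+\alpha}.
\]
This handles the first term in \eqref{three}, and the second one where $|\sin2\pi p|\ge L^{-1}$. The rest of the second term is $O(\log L)$, as one sees by using $p$ as the variable. For the third term, put $\phi=\chi(|\lambda|/L)v(\lambda+i)\ge0$. On $\R$ we have $(p'-1)1_E\le\Re p'=1+\partial_yv$, and Green's formula gives
\[
\int_\R\phi\,(1+\partial_yv)=\int_\R\phi-\iint_{\C_+}\nabla\phi\cdot\nabla v\lesssim L^{2\alpha}.
\]
This proves the claim. Using it at the scales $2^jL$, we see that the mean in $x$ of \eqref{zyg} is $O(L^{\alpha-1/2}\log L)$. Since $\mathrm d\omega_L\gtrsim L^{-1}\mathrm d\xi$ on $[-L,L]$, the lemma follows.
\end{proof}

For a real function $f$ that is smooth on each $\overline{G_n}$, define a vector field on the torus by
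\[
X[f]=\frac1{\pi i}\int_Gf\,g_{12}\dd\xi .
\]
On $G$ we have $\partial\gamma/\partial\overline q=\frac12g_{12}$. Hence $X_n:=X[1_{G_n}]$ generates the $2\pi$-periodic flow of $I_n$. Let $F$ be holomorphic around the slits $\overline{G_n}$, continuous up to their sides, and such that $F(\overline\lambda)=\overline{F(\lambda)}$. Collapsing small positive contours onto the slits gives
\begin{equation}\label{contour}
X[\Re F]=-\frac1{2\pi i}\oint Fg_{12}\dd\lambda .
\end{equation}
In particular, \eqref{exp} shows that equation \eqref{qeq} is exactly $\partial_tq=X[\Re4p^2]$.

Every $X[f]$ is a combination of the $X_n$. To see this, solve the Dirichlet problem on the sphere slit along $\overline G$ with data $f-c_n$ on $G_n$. Choose the constants $c_n$ so that the solution $U$ has minimal Dirichlet integral and $U(\infty)=0$. By minimality, $U$ has zero flux around each slit. So $U$ is the real part of a function $F=U+iW$ as above, holomorphic off $\overline G$, with $F(\infty)=0$ and $W=0$ on $E$. Moving the contour in \eqref{contour} to infinity gives
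\begin{equation}\label{freq}
X[f]=\sum_nc_nX_n .
\end{equation}
The $c_n$ are constant on the torus. Therefore all the flows of the fields $X[f]$ commute. These include \eqref{reg}, for which $f=2\Re\frac c{\xi-i\kappa}$.

We need to estimate the $c_n$ when $f$ is a function of $p$. Let $1=\sum_L\chi_L$ be a smooth dyadic partition of unity on $\R$, with $L=1,2,4,\dots$ and $\langle\cdot\rangle\sim L$ on the support of $\chi_L$. Let $\Sigma=\{z:|\Im z|\le C_1\langle\Re z\rangle^\alpha\}$ with $C_1$ large. For $\Psi$ holomorphic near $\Sigma$ and real on $\R$, define on $\overline{\C_+}$
\[
f_L^\Psi=\chi(y/L)\,\chi_L(\Re p)\,\bigl(\Re\Psi(\Re p+iv)-\Psi(\Re p)\bigr).
\]
By Lemma~\ref{quasi}, this function is well defined and supported where $\langle\lambda\rangle\sim L$. It vanishes on $E$, and $\sum_Lf_L^\Psi=\Re\Psi(p)-\Psi(\frac n2)$ on $G_n$. Suppose that $|\Psi''|+L|\Psi'''|\le\epsilon_L$ on the part of $\Sigma$ over the support of $\chi_L$. Since $\Re\Psi(z+iv)-\Psi(z)=-\int_0^v(v-r)\Re\Psi''(z+ir)\dd r$ for real $z$, we have
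\[
|f_L^\Psi|\lesssim\epsilon_Lv^2,\qquad |\nabla f_L^\Psi|\lesssim\epsilon_L\bigl(v|\nabla v|+L^{-1}v^2(1+|\nabla v|)\bigr).
\]
Lemma~\ref{quasi} then gives
\begin{equation}\label{fL}
\|f_L^\Psi\|_{L^\infty}+\|\nabla f_L^\Psi\|_{L^2(\C_+)}\lesssim\epsilon_LL^{2\alpha}.
\end{equation}
By Lemma~\ref{pert}, $|p(i\kappa)-i\kappa|\lesssim1$. We fix $\kappa_1\ge\kappa_0$ such that $|z-p(i\kappa)|\gtrsim\langle z\rangle+\kappa$ for all $z\in\Sigma$ and $\kappa\ge\kappa_1$.

\begin{lemma}\label{lowfreq}
Assume $\epsilon_L\lesssim1$. There is $c_*>0$ such that the coefficients $c_{L,n}$ of $X[f_L^\Psi]$ in \eqref{freq} satisfy $|c_{L,n}|\lesssim\langle n\rangle L^{2\alpha-1}$ for $\langle n\rangle\le c_*L$.
\end{lemma}

\begin{proof}
Let $F=U+iW$ be as above, and set $\mathcal D(r)=\iint_{D_r}|F'|^2$. By minimality and \eqref{fL}, $\mathcal D(\infty)\lesssim L^{4\alpha}$. Choose $r_0\sim L$ such that $f_L^\Psi=0$ on $[-r_0,r_0]$.

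\emph{Decay of the energy.} On $[-r_0,r_0]$ we have $W=0$ on $E$ and $\partial_yW=\partial_\xi U=0$ on $G$. Hence for $r\le r_0$, $\mathcal D(r)$ is the integral of $W\partial_rW$ over the half-circle of radius $r$. If both $r$ and $-r$ lie in $E$, then $W$ vanishes at the ends of this arc, and Wirtinger's inequality gives $\mathcal D(r)\le\frac r2\mathcal D'(r)$. By Lemma~\ref{quasi}, the other radii $r\ge1$ form a set of bounded measure for $\mathrm dr/r$. Integrating this Carleman-type inequality, we get
\begin{equation}\label{Dr}
\mathcal D(r)^{1/2}\lesssim L^{2\alpha}\min(1,r/L),\qquad r\ge1 .
\end{equation}

\emph{Oscillation of $U$.} Let $1\le r\le r_0/2$. There is $r'\in[r,2r]$ such that $U$ oscillates by $O(\mathcal D(2r)^{1/2})$ on the half-circle of radius $r'$. Truncate $U$ inside $D_{r'}$ at its maximum and minimum over this arc. The result still equals $f_L^\Psi$ minus a constant on each gap, and its Dirichlet integral is not larger. By minimality it equals $U$. So the oscillation of $U$ on $D_r$ is $O(rL^{2\alpha-1})$.

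\emph{One value of $U$.} Put $\zeta=p(i\kappa_1)$ and $\Upsilon(z)=\log((z-\zeta)(z-\overline\zeta))$. The map $p$ is injective on $\C_+$, because $\Re p'>0$. The residue theorem gives
\[
2\pi iF(i\kappa_1)=\int_\R F\,\Upsilon'(p)p'\dd\xi .
\]
The integrand is real on $E$. On $G_n$ its imaginary part is $U\dd\Im\Upsilon(p)+W\dd\Re\Upsilon(p)$. The first term integrates to zero: both $U$ and $\Upsilon(p)$ are functions of $\gamma$ on $G_n$, and $\gamma$ vanishes at both ends. By Stokes' formula,
\[
2\pi U(i\kappa_1)=\sum_{L'}\int_\R W\dd f_{L'}^\Upsilon=\sum_{L'}\iint_{\C_+}\mathrm dW\wedge\mathrm df_{L'}^\Upsilon .
\]
For $\Upsilon$, \eqref{fL} holds with $\epsilon_{L'}\lesssim(L')^{-2}$. Using \eqref{Dr} and $2\alpha<1$, we find
\[
|U(i\kappa_1)|\lesssim\sum_{L'}L^{2\alpha-1}L'\,(L')^{2\alpha-2}\lesssim L^{2\alpha-1}.
\]
Finally, $c_{L,n}=-U$ on $G_n$, and both $G_n$ and $i\kappa_1$ lie in $\overline{D_r}$ for some $r\sim\langle n\rangle$.
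\end{proof}

We can now choose the regularized flow. For $\kappa\ge\kappa_1$ put
\[
\zeta=p(i\kappa),\qquad \Psi_0(z)=\frac{4|\zeta|^2z^2}{(z-\zeta)(z-\overline\zeta)},\qquad c=\frac{4|\zeta|^2\zeta^2}{(\zeta-\overline\zeta)\,p'(i\kappa)} .
\]
By \eqref{contour} and \eqref{exp}, $X[\Re\Psi_0(p)]=-4i|\zeta|^2q+X^c$. The flow of this field is
\[
S_t^\kappa q=\e^{-4i|\zeta|^2t}\,\Theta_{tc}q .
\]

\begin{proposition}\label{diff}
With $\delta_1=(s-\sigma)^3/8$, we have $\|S_tq-S^\kappa_tq\|_{H^\sigma}\lesssim\langle t\rangle\kappa^{-\delta_1}$.
\end{proposition}

\begin{proof}
Put $\mu=(1-2\alpha)/4$, $L_0=\kappa^{1/4}$ and $\varepsilon=\langle t\rangle\kappa^{-\mu}$. The left side is bounded, so we may assume $\varepsilon\le1$. Since the flows commute, $S_tq$ is the image of $S^\kappa_tq$ under the time-one flow of $X[t\Re\Psi(p)]$, where
\[
\Psi(z)=4z^2-\Psi_0(z)=\frac{4z^3(z-2\Re\zeta)}{(z-\zeta)(z-\overline\zeta)} .
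\]
Cauchy's estimates give $\epsilon_L\lesssim\min(1,L^2\kappa^{-2})$ for this function. We write
\[
X[t\Re\Psi(p)]=\sum_n\vartheta_nX_n+X\Bigl[t\sum_{L\le L_0}f_L^\Psi\Bigr],\qquad \vartheta_n=t\Psi(\tfrac n2)+t\sum_{L>L_0}c_{L,n}.
\]
By \eqref{fL}, the function in the last bracket is $O(\varepsilon)$. By Lemma~\ref{lowfreq}, $|\vartheta_n|\lesssim\varepsilon\langle n\rangle$ for $\langle n\rangle\le c_*L_0$. For the other $n$, we have $\varepsilon\langle n\rangle\gtrsim1$.

The time-one flow does not change if each $\vartheta_n$ is replaced by its representative in $(-\pi,\pi]$. Since $\langle\xi\rangle\sim\langle n\rangle$ on $G_n$, it is thus the time-one flow of a field $X[f]$ with
\[
|f(\xi)|\lesssim\min(1,\varepsilon\langle\xi\rangle).
\]
As in \eqref{V}, this field has the Lax matrix $V=\frac1{2\pi}\int_Gf(\xi)g(\xi)(\xi-\lambda)^{-1}\dd\xi$. Along its flow, $\partial_ta=V_{12}+2V_{11}a-V_{21}a^2$. At $\lambda=i\kappa_0$, Lemma~\ref{gap} gives
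\[
\|\partial_ta\|_{L^1(\T)}\lesssim\sum_L\min(1,\varepsilon L)\,L^{\alpha-1/2}\log(2L)\lesssim\varepsilon^\mu .
\]
So the functions $a(\cdot,i\kappa_0)$ of $S_tq$ and $S^\kappa_tq$ differ by $O(\varepsilon^\mu)$ in $L^1\subset H^{-1}$. Both are bounded in $H^{1+s}$. By interpolation, they differ by $O(\varepsilon^{\mu(s-\sigma)/2})$ in $H^{1+\sigma}$. We conclude by Lemma~\ref{pert} with $r=\sigma$, since $\mu\ge(s-\sigma)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
By density and well-posedness in $L^2$, it suffices to prove the bounds for finite-gap potentials $q,\tilde q$. The first bound is Corollary~\ref{apriori}. Let $\Delta=\|q-\tilde q\|_{H^\sigma}$. By Lemma~\ref{pert} and \eqref{pv}, $p(i\kappa)$ and $p'(i\kappa)$ are Lipschitz functions of $q\in H^\sigma$, uniformly in $\kappa$, and $\Re p'(i\kappa)\gtrsim1$. Hence
\[
|c|\lesssim\kappa^3,\qquad |c-\tilde c|+\bigl||\zeta|^2-|\tilde\zeta|^2\bigr|\lesssim\kappa^3\Delta .
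\]
Moreover, $\Theta_{tc}\tilde q=\Theta_{t(c-\tilde c)}\Theta_{t\tilde c}\tilde q$. By \eqref{DX} and Propositions~\ref{poly} and~\ref{diff},
\[
\|S_tq-S_t\tilde q\|_{H^\sigma}\lesssim(\langle t\rangle\kappa^3)^{100}\Delta+\langle t\rangle\kappa^{-\delta_1}.
\]
The choice $\kappa=\kappa_1+\Delta^{-1/301}$ gives the bound $\langle t\rangle^{100}\Delta^{\delta_1/301}$. As the left side is bounded, we may replace this bound by its hundredth root. This is the H\"older estimate.

If $L^2$ data $f_j$ converge in $H^s$, the solutions therefore converge in $H^\sigma$, locally uniformly in $t$. Corollary~\ref{apriori}(a) gives $\sup_{j,t}\|S_tf_j\|_{s,\kappa}\to0$ as $\kappa\to\infty$, so they also converge in $H^s$. This yields the extension.
\end{proof}

\section{Local error of time discretization}\label{sec5}

We return to the normalization \eqref{nls}, \eqref{wick}. Let $\varphi_tf=\e^{-2itm(f)}S_tf$ be the flow of \eqref{nls}, and let $\varphi^K_t$ be the flow of the filtered equation
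\[
i\partial_tu=-\partial_x^2u+\Pi_K\bigl(|\Pi_Ku|^2\Pi_Ku\bigr).
\]
Let $A\ge1$ and $t_*=c_1A^{-2}$ with $c_1$ small. Since $H^1$ is an algebra, for $0\le t\le t_*$ both flows map the $H^1$ ball of radius $A$ into the ball of radius $2A$. The following lemma is all that we need to know about the scheme.

\begin{lemma}[Local error]\label{local}
If $\|f\|_{H^1}\le A$ and $\tau\le t_*$, then
\[
\|\Phi_\tau(f)-\varphi_\tau^Kf\|_{H^1}+\|\Phi_\tau(f)-\varphi_\tau f\|_{L^2}\lesssim\tau^{5/4}A^5 .
\]
\end{lemma}

\begin{proof}
Replacing $\varphi_r^Kf$ by $\e^{ir\partial_x^2}f$ in Duhamel's integral costs $O(\tau^2A^5)$ in $H^1$. The result differs from \eqref{scheme} only in that $(\e^{ir\partial_x^2}z)^2$ stands in place of $\e^{ir\partial_x^2}z^2$, where $z=\Pi_Kf$. The symbols of these two quadratic expressions differ by at most $2r|k_1k_2|$. By Young's inequality, for $r\le\tau$,
\[
\|(\e^{ir\partial_x^2}z)^2-\e^{ir\partial_x^2}z^2\|_{H^1}\lesssim\tau\,\|\langle k\rangle k\hat z_k\|_{l^2}\|k\hat z_k\|_{l^1}\lesssim\tau K^{3/2}A^2=\tau^{1/4}A^2 .
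\]
This gives the first bound. On the ball of radius $2A$, the filtered and unfiltered nonlinearities differ by $O(A^3K^{-1})$ in $L^2$. Hence $\|\varphi_\tau f-\varphi^K_\tau f\|_{L^2}\lesssim\tau^{3/2}A^3$, which gives the second bound.
\end{proof}

\section{Global error analysis}\label{sec6}

\begin{proposition}\label{global}
Let $s,\sigma,\theta$ be as in Theorem~\ref{stab}, let $\|u_0\|_{H^s}\le R$, and let $N=\tau^{-\theta/160}$. For $\tau\le\tau_0$,
\[
\|u^n_\tau-\varphi_{t_n}u^0_\tau\|_{L^2}\lesssim N^{-1},\qquad 0\le t_n\le N .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a bound in $H^1$.} The filtered flow conserves $\mathcal E(f)=\|f\|_{H^1}^2+\frac12\|\Pi_Kf\|_{L^4}^4$. Since $\|u^0_\tau\|_{H^1}\lesssim N^{3/2}$, we can choose $A\sim N^3$ with $\mathcal E(u^0_\tau)+1\le A^2$. As long as $\|u^n_\tau\|_{H^1}\le A$, Lemma~\ref{local} shows that one step changes $\mathcal E$ by $O(\tau^{5/4}A^8)$. Up to time $N$, these changes add up to $O(N^{25}\tau^{1/4})$. This tends to zero, because $\tau\le N^{-160}$. By induction, $\|u^n_\tau\|_{H^1}\le A$ for $t_n\le N$.

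\emph{Step 2: short intervals.} For solutions bounded by $2A$ in $H^1$, Gronwall's lemma gives a bounded $L^2$ Lipschitz constant up to time $t_*$. Summing the local errors, we obtain
\begin{equation}\label{block}
\|u_\tau^{n+j}-\varphi_{t_j}u^n_\tau\|_{L^2}\lesssim\tau^{1/4}A^3,\qquad t_j\le t_*,\quad t_{n+j}\le N .
\end{equation}

\emph{Step 3: long intervals.} Suppose that $\|f_j\|_{H^s}\lesssim1$ and $\|f_j\|_{H^1}\le2A$ for $j=1,2$, and that $\Delta=\|f_1-f_2\|_{L^2}\le1$. The masses differ by $O(A\Delta)$, so Theorem~\ref{stab} gives $\|\varphi_tf_1-\varphi_tf_2\|_{H^{-1}}\lesssim\langle t\rangle A\Delta^\theta$. Conservation of mass and energy gives $\|\varphi_tf_j\|_{H^1}\lesssim A^2$. By interpolation,
\begin{equation}\label{hold}
\|\varphi_tf_1-\varphi_tf_2\|_{L^2}\lesssim\langle t\rangle A^2\Delta^{\theta/2}.
\end{equation}

Let $R_1$ be the bound for $\|\varphi_tu^0_\tau\|_{H^s}$ from Theorem~\ref{stab}. Assume by induction that $\|u^j_\tau\|_{H^s}\le R_1+1$ for $j<n$. Choose $0=n_0<\dots<n_J=n$ with $t_{n_{j+1}}-t_{n_j}\le t_*$ and $J\lesssim NA^2$. Then
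\[
u^n_\tau-\varphi_{t_n}u^0_\tau=\sum_{j<J}\Bigl(\varphi_{t_n-t_{n_{j+1}}}u_\tau^{n_{j+1}}-\varphi_{t_n-t_{n_{j+1}}}\varphi_{t_{n_{j+1}}-t_{n_j}}u_\tau^{n_j}\Bigr).
\]
By Theorem~\ref{stab} and \eqref{block}, the two arguments in each term are bounded in $H^s$ in terms of $R_1$ alone. Thus \eqref{hold} applies, and
\[
\|u^n_\tau-\varphi_{t_n}u^0_\tau\|_{L^2}\lesssim N^2A^4(\tau^{1/4}A^3)^{\theta/2}\lesssim N^{19}\tau^{\theta/8}=N^{-1}.
\]
For small $\tau_0$ this implies $\|u^n_\tau\|_{H^s}\le R_1+1$, which closes the induction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec7}

We begin with (i). Replacing $s$ by $(s+\sigma)/2$, we may assume $s<0$. Take $\beta=\theta/160$. Since $\e^{2itm(u^0_\tau)}\varphi_tu^0_\tau=S_t\Pi_Nu_0$, Proposition~\ref{global} and Theorem~\ref{stab} give, for $t_n\le N$,
\[
\bigl\|\e^{2it_nm(u^0_\tau)}u^n_\tau-w(t_n)\bigr\|_{H^\sigma}\lesssim N^{-1}+\langle t_n\rangle\|(1-\Pi_N)u_0\|_{H^\sigma}^\theta\lesssim\langle t_n\rangle N^{-\theta(s-\sigma)} .
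\]
This is the claim with $\delta=\beta\theta(s-\sigma)$.

For (ii), we may assume $s\le\frac12$. Let $\theta$ and $\beta=\theta/160$ correspond to the pair of exponents $(-\frac18,-\frac14)$. We estimate the low frequencies by Theorem~\ref{stab} and the high frequencies by Corollary~\ref{apriori}(b), which extends to $H^s$ data by density. This gives
\[
\|S_t\Pi_Nu_0-S_tu_0\|_{L^2}\lesssim\kappa^{1/4}\langle t\rangle N^{-\theta/4}+\kappa^{-s}.
\]
With $\kappa=N^{\theta/2}$, the right side is $O(\langle t\rangle N^{-s\theta/4})$. Since $|m(\Pi_Nu_0)-m(u_0)|\lesssim N^{-2s}$, the same bound holds for $\varphi_t$ in place of $S_t$. Proposition~\ref{global} now gives (ii) with $\delta=s\beta\theta/4$.

Part (iii) is the case $s=-\frac12$ of Proposition~\ref{example} below. \qed

\section{Proof of Lemma \ref{cancel}}\label{sec8}

Put $\ell=H^{-3}$ and $\eta'=H^{-10}$. The function $\log\|T\|$ is subharmonic, at most $H$, and symmetric about $\R$. We shall use the following fact, for $|\Re\lambda|\le2B+1$ and $|\Im\lambda|\le1$.
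\begin{itemize}
\item[($*$)] Let $\Lambda'\ge1$ and $D\le1$. If $\|T\|\le\Lambda'$ on a continuum $\mathcal K$ of diameter at least $D$, and $\operatorname{dist}(\lambda,\mathcal K)\le2DH^{-3}$, then $\|T(\lambda)\|\le2\Lambda'$.
\end{itemize}
Indeed, remove $\mathcal K$ from the disc of radius $D/2$ about $\lambda$. By Beurling's projection theorem \cite[Chapter III]{GM}, the harmonic measure at $\lambda$ of the outer circle is $O(H^{-3/2})$. Hence $\log\|T(\lambda)\|\le\log\Lambda'+O(H^{-1/2})$.

Define
\[
E_\pm=\{\xi\in[-2B,2B]:\ \|T_\pm(\xi+i\eta)\|\ge10\Lambda\}.
\]
We first show that $\operatorname{dist}(E_+,E_-)\ge\ell$. Suppose that there are points $\mu_\pm\in E_\pm+i\eta$ with $|\mu_+-\mu_-|<\ell$. The product bound gives $\|T(\mu_\pm)\|\ge9\Lambda$. Let $\mathbb D$ be the open disc of radius one about $\Re\mu_+$, and set
\[
\lambda^*=\Re\lambda+i\max(|\Im\lambda|,\eta'),\qquad \mathcal U_\pm=\{\lambda\in\mathbb D:\ \|T_\pm(\lambda^*)\|>\Lambda\}.
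\]
The sets $\mathcal U_\pm$ are open and disjoint, and $\mu_\pm\in\mathcal U_\pm$. So the compact set $\partial\mathcal U_+$ separates $\mu_+$ from $\mu_-$ in the plane. Then one of its components $\mathcal K$ separates them \cite[Chapter V]{N}. This component meets the segment $[\mu_+,\mu_-]$ at a point $\lambda_0=\lambda_0^*$. No point of $\mathcal K$ lies in $\mathcal U_+\cup\mathcal U_-$, so
\[
\|T(\lambda^*)\|\le2\Lambda,\qquad\lambda\in\mathcal K\cap\mathbb D .
\]

Suppose first that $\mathcal K$ meets $\partial\mathbb D$. Then a subcontinuum inside $\mathbb D$ joins $\lambda_0$ to the concentric circle of radius $\frac34$. Its image under $\lambda\mapsto\lambda^*$ is a continuum through $\lambda_0$ of diameter at least $\frac12$. By ($*$), $\|T(\mu_+)\|\le4\Lambda$, a contradiction.

Suppose next that $\mathcal K\subset\mathbb D$. We claim that $\|T\|\le4\Lambda$ on $\mathcal K$. This is clear where $|\Im\lambda|\ge\eta'$. If $\lambda\in\mathcal K$ and $|\Im\lambda|<\eta'$, then the image $\mathcal K^*$ contains points at the heights $\eta$ and $\eta'$. So its diameter is at least $\eta/2$. Since $|\lambda-\lambda^*|\le2\eta'\le\eta H^{-3}$, the claim follows from ($*$). But one of the points $\mu_\pm$ lies in a bounded component of $\C\setminus\mathcal K$. There $\|T\|\le4\Lambda$ by the maximum principle, again a contradiction.

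Now let $\mathcal J$ be the open $\ell/2$-neighbourhood of $E_-$ in $\R$. By assumption $E_-\subset[-B,B]$, so $\mathcal J$ is a union of $O(B/\ell)$ intervals inside $(-2B,2B)$. On the two lines $\Im\lambda=\pm\eta$ we have the following.
\begin{itemize}
\item If $\xi\notin\mathcal J$, then $|\mathcal Q(T_-)|\le100\Lambda^2$.
\item If $\xi\in\mathcal J$, then $\xi\notin E_+$, and so $|\mathcal Q(T_-)-\mathcal Q(T)|\lesssim\|T_-\|\|T_+\|+\|T_+\|^2\lesssim\Lambda^2$.
\end{itemize}
Up to an error $O(B\Lambda^2)$, the integral in the lemma therefore equals
\[
\int_{\mathcal J}\bigl[\mathcal Q(T(\xi+i\eta))-\mathcal Q(T(\xi-i\eta))\bigr]\dd\xi .
\]
The function $\mathcal Q(T)$ is holomorphic across $\R$. By Cauchy's theorem, this integral reduces to integrals over the vertical segments at the endpoints of $\mathcal J$. Such an endpoint $\xi$ is at distance at least $\ell/2$ from $E_+\cup E_-$. Hence $\|T\|\le20\Lambda$ on $[\xi-\frac\ell2,\xi+\frac\ell2]+i\eta$. By ($*$) with $D=\ell$, we get $\|T\|\le40\Lambda$ on the vertical segment. These segments have total length $O(B\eta/\ell)$, which ends the proof. \qed

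\section{An example}\label{sec9}

\begin{proposition}\label{example}
Let $-\frac12\le s<0$. For all large integers $J$ there are two smooth solutions of \eqref{wick} with the following properties. Their data are bounded in $H^s$ uniformly in $J$ and have the same Fourier modes $|k|<J$. Their means differ by at least $cJ^{-2-4s}$ for all $t\in[\frac12,1]$.
\end{proposition}

A method that reads only the modes $|k|<J$ returns the same output for both data. For one of them its error is therefore at least $\frac c2J^{-2-4s}$, in every $H^\sigma$. For $s=-\frac12$ this proves Theorem~\ref{main}(iii). For $J\sim\tau^{-1/2}$ it gives the restriction $\delta\le1+2s$.

\begin{proof}
We use the normalization \eqref{qeq}. The function $\e^{-i(\omega-4m(\phi))t}\phi(x-\nu t)$ is a solution if
\begin{equation}\label{tw}
(k^2-\nu k-\omega)\hat\phi_k+2\widehat{(|\phi|^2\phi)}_k=0,\qquad k\in\mathbb Z .
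\end{equation}
We look for real Fourier coefficients, with $\epsilon=(\epsilon_0,\epsilon_1)=(\hat\phi_0,\hat\phi_1)$ small and $(\nu,\omega)$ near $(1,0)$. The analytic implicit function theorem solves the equations with $k\ne0,1$ for the remaining part of $\phi$ in $H^2$. This part is $O(|\epsilon|^3)$, and to leading order $\hat\phi_2=-\epsilon_0\epsilon_1^2$ and $\hat\phi_{-1}=-\epsilon_0^2\epsilon_1$.

By the symmetries $\phi\mapsto\pm\phi(\cdot+\pi)$, equation $k\in\{0,1\}$ of \eqref{tw} is odd in $\epsilon_k$ and even in the other amplitude. After division by $\epsilon_k$, these two equations determine $\nu$ and $\omega$ as analytic functions of $(\epsilon_0^2,\epsilon_1^2)$. The equation $k=0$ gives
\[
\omega=2\epsilon_0^2+4\epsilon_1^2-2\epsilon_1^4+O(\epsilon_0^2|\epsilon|^2+|\epsilon|^6),\qquad\text{while}\qquad m(\phi)=\epsilon_0^2+\epsilon_1^2+O(|\epsilon|^6).
\]
Take $\epsilon_0=J^{-1}$ and $\epsilon_1=J^{-1-s}$, and rescale:
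\[
q_J(t,x)=J\e^{-iJ^2(\omega-4m(\phi))t}\phi(Jx-\nu J^2t).
\]
This solution is smooth and bounded in $H^s$. Its datum agrees with the constant $1$ on the modes $|k|<J$. Its mean is
\[
\exp\bigl(2it+2it(1+o(1))J^{-2-4s}\bigr),
\]
whereas the solution with datum $1$ is $\e^{2it}$.
\end{proof}

\end{document}
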